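\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\Q}{\mathcal Q}
\newcommand{\B}{\mathcal B}
\DeclareMathOperator{\Span}{span}
\DeclareMathOperator{\sgn}{sgn}

\title{A reverse Busemann intersection inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the intersection body of an origin-symmetric convex
body $K\subset\R^3$ has volume at least $(6+\pi^2/8)|K|^2$, with
equality exactly for parallelepipeds. This is the sharp reverse form
of Busemann's intersection inequality in dimension three. It is a
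case of a sharp inequality for planar sections which holds in every
dimension $n\geq3$. We also prove that, among $n$-dimensional normed
spaces whose unit balls have a given volume, $\ell_\infty^n$ minimizes
the volume of the set of contractions from $\ell_2^d$, for every $d$.
The proofs keep $K$ fixed and symmetrize a second body, which encodes
the coefficients of a multilinear integral over $K$.
\end{abstract}

\section{Introduction}
\label{sec:introduction}

A \emph{symmetric body} is a compact convex set $K=-K$ with nonempty
interior. We write $|K|$ for its volume, $|\cdot|_k$ for
$k$-dimensional volume, $h_K$ for the support function, $K^\circ$ for
the polar body, and $\omega_d$ for the volume of the Euclidean unit
ball $B_2^d$. The intersection body $IK$ of $K\subset\R^n$, introduced
by Lutwak \cite{L}, has radial function
$u\mapsto|K\cap u^\perp|_{n-1}$. Thus
\[
 |IK|=\frac1n\int_{\mathbb S^{n-1}}|K\cap u^\perp|_{n-1}^n\dd u .
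\]
The ratio $|IK|/|K|^{n-1}$ is invariant under linear maps, and
Busemann \cite{Bu} proved in 1953 that ellipsoids maximize it.
It is constant on planar symmetric bodies. Its minimum is closely tied
to the slicing problem \cite{MP}. We know of no dimension $n\geq3$ in
which the minimum over symmetric bodies has been determined.

Our starting point is the logarithmic Brascamp--Lieb inequality of
Kolesnikov \cite{K}, which expresses the gain that evenness brings to
the Brascamp--Lieb variance inequality. Its hypothesis is the local
form of the logarithmic Brunn--Minkowski inequality of B\"or\"oczky,
Lutwak, Yang, and Zhang \cite{BLYZ}. A proof of the latter has been
given by OpenAI \cite{O}, and Liu, Sun, and Xiong \cite{LSX} treat
centered bodies and the equality cases. That inequality can be read as
a statement about sets of the form
\begin{equation}\label{eq:family}
 \{(x,y)\in\R^n\times\R^n:
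   (\langle u,x\rangle,\langle u,y\rangle)\in R_u
   \text{ for all }u\in\mathbb S^{n-1}\}.
\end{equation}
If the $R_u$ are centered rectangles with sides parallel to the axes,
then replacing each by a square of the same area does not decrease the
volume of \eqref{eq:family}. We ask what happens when the squares are
in turn replaced by another shape of the same area. For hexagons, the
answer determines the minimum of Busemann's ratio in $\R^3$.

The tools are classical. Monotonicity of multilinear integrals under
Steiner symmetrization is due to Rogers \cite{R} and to Brascamp, Lieb,
and Luttinger \cite{BLL}. Writing powers of section volumes as averages
of such integrals goes back to Drury \cite{D} and Christ \cite{C}. In
those works one symmetrizes the integrand and obtains upper bounds. We
symmetrize the coefficients, and the same monotonicity then gives lower
bounds attained by the cube. The closest earlier result of this kind
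that we know is Ball's volume ratio theorem \cite{B89,B91}, which is a
limiting case of Theorem~\ref{thm:operators}.

We do not settle the problem in general. The reverse intersection
inequality for $n\geq4$, and the sharp slicing conjecture for symmetric
bodies, are not proved here. Section~\ref{sec:remarks} explains how
they fit into the same scheme and where the argument stops.

\subsection{The injective product}

For symmetric bodies $K\subset\R^n$ and $R\subset\R^d$, let
\[
 K\otimes R=\{X\in\R^{n\times d}:\langle a,Xb\rangle\leq1
       \text{ for all }a\in K^\circ,\ b\in R^\circ\}.
\]
This is the unit ball of the injective tensor norm. By the bipolar
theorem it has the two descriptions
\begin{equation}\label{eq:two}
 K\otimes R=\{X:XR^\circ\subset K\}=\{X:X^{T}K^\circ\subset R\}.
\end{equation}
Put
\[
 \Q(K,R)=\frac{2^{nd}\,|K\otimes R|}{|K|^d\,|R|^n}.
\]
For invertible matrices $S$ and $T$ we have
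$(SK)\otimes(TR)=S(K\otimes R)T^{T}$. Hence $\Q$ is unchanged by a
linear map of either body. It is continuous in $R$, because
$R\subset\lambda R'$ implies $K\otimes R\subset\lambda(K\otimes R')$.
Also, \eqref{eq:two} gives
\begin{equation}\label{eq:product}
 \Q(K,R\times R')=\Q(K,R)\,\Q(K,R'),\qquad \Q(K,[-1,1])=1,
\end{equation}
and transposition gives $\Q(K,R)=\Q(R,K)$. In particular, $\Q(K,R)=1$
whenever one of the two bodies is a parallelotope.

\subsection{The main theorem}

Let $|x\wedge y|$ be the area of the parallelogram spanned by $x$ and
$y$. For a symmetric body $K\subset\R^n$, $n\geq3$, define the linear
invariant
\[
 \B(K)=\frac1{|K|^2}\int_K\int_K
       \frac{|K\cap\Span(x,y)|_2}{|x\wedge y|}\dd x\dd y .
\]

\begin{theorem}[A reverse intersection inequality]\label{thm:main}
Every symmetric body $K\subset\R^n$, $n\geq3$, satisfies
\begin{equation}\label{eq:planes}
 \B(K)\geq\B([-1,1]^n),
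\end{equation}
with equality if and only if $K$ is a parallelotope. For $n=3$, this
inequality is equivalent to
\begin{equation}\label{eq:main}
 |IK|\geq\Bigl(6+\frac{\pi^2}{8}\Bigr)|K|^2 .
\end{equation}
\end{theorem}

Together with Busemann's theorem, \eqref{eq:main} gives the exact range
in $\R^3$:
\[
 7.233\ldots=6+\frac{\pi^2}8\leq\frac{|IK|}{|K|^2}
 \leq\frac{3\pi^2}4=7.402\ldots
\]
Our second result concerns operators defined on a Euclidean space.

\begin{theorem}[Euclidean contractions]\label{thm:operators}
For every symmetric body $K\subset\R^n$ and every $d\geq2$,
\begin{equation}\label{eq:operators}
 \bigl|\{X\in\R^{n\times d}:XB_2^d\subset K\}\bigr|
 \geq\omega_d^{\,n}\Bigl(\frac{|K|}{2^n}\Bigr)^d,
\end{equation}
with equality if and only if $K$ is a parallelotope.
\end{theorem}

For $d=2$, this says that the complexification
$\{x+iy:x\cos\theta+y\sin\theta\in K\text{ for all }\theta\}$ has
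volume at least $(\pi/4)^n|K|^2$.

\section{Proof of the main theorem}
\label{sec:proof}

We first show that $\Q(K,R)$ does not decrease when the chords of $R$
are moved towards their symmetric position. Every symmetric hexagon
arises from a parallelogram by such a movement. We then express $\B(K)$
as an integral of the volumes $|K\otimes R|$ over hexagons and
parallelograms. The equality cases and the numerical constant are
treated last.

\subsection{Chord movements}

Let $R\subset\R^{d-1}\times\R$ be a symmetric body, and let $P$ be its
projection onto $\R^{d-1}$. For $y\in P$, denote by $m(y)$ the midpoint
and by $\ell(y)$ the half-length of the chord over $y$. The function
$m$ is odd, $\ell$ is even, and $\ell\pm m$ are concave. Set
\begin{equation}\label{eq:movement}
 R_t=\{(y,s):y\in P,\ |s-t\,m(y)|\leq\ell(y)\},\qquad -1\leq t\leq1 .
\end{equation}
The functions $\ell\pm tm$ are convex combinations of $\ell+m$ and
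$\ell-m$. Each $R_t$ is therefore a symmetric body, and $|R_t|=|R|$.
Here $R_1=R$, and $R_0$ is the Steiner symmetral of $R$.

Write a matrix as $X=(Y,x)$, where $x\in\R^n$ is its last column. By
the second description in \eqref{eq:two}, $X$ lies in $K\otimes R_t$
exactly when $Y\in K\otimes P$ and $x$ lies in the compact convex set
\[
 F_t(Y)=\bigl\{x\in\R^n:
   |\langle a,x\rangle-t\,m(Y^{T}a)|\leq\ell(Y^{T}a)
   \text{ for all }a\in K^\circ\bigr\}.
\]
The next lemma is the argument of \cite{R,BLL}, applied to $R$.

\begin{lemma}\label{lem:chords}
For $|t|\leq1$ we have $\Q(K,R_t)\geq\Q(K,R)$. If equality holds for
$t=0$, then for almost every $Y\in K\otimes P$ the set $F_1(Y)$ either
has volume zero or has a center of symmetry.
\end{lemma}

\begin{proof}
Fix $Y$ for which $F_1(Y)$ is nonempty. From the definition,
$F_{-1}(Y)=-F_1(Y)$ and
\[
 F_t(Y)\supset\frac{1+t}2F_1(Y)+\frac{1-t}2F_{-1}(Y).
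\]
The Brunn--Minkowski inequality gives $|F_t(Y)|\geq|F_1(Y)|$. This
also holds when $F_1(Y)$ is empty. Integration in $Y$ proves the first
assertion.

If $\Q(K,R_0)=\Q(K,R)$, then $|F_0(Y)|=|F_1(Y)|$ for almost every $Y$.
When this volume is positive, the equality case of the Brunn--Minkowski
inequality \cite[Theorem 7.1.1]{S} shows that $-F_1(Y)$ is a translate
of $F_1(Y)$.
\end{proof}

\begin{lemma}\label{lem:hexagon}
In suitable linear coordinates, every origin-symmetric convex hexagon
$H$ has the form $R_t$, where $R$ is a parallelogram and $|t|<1$.
Consequently, $\Q(K,H)\geq1$.
\end{lemma}

\begin{proof}
List the vertices in cyclic order as $v_1,v_2,v_3,-v_1,-v_2,-v_3$.
The diagonal joining $v_2$ and $-v_3$ strictly separates $v_1$ from the
origin. Choose coordinates $(y,s)$ in which $v_1=(1,0)$ and
$v_2+v_3=(0,2)$. Then, for some $0<c<1$ and $t\in\R$,
\[
 v_2=(c,\,tc+1),\qquad -v_3=(c,\,tc-1).
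\]
On $P=[-1,1]$ define
\[
 \ell(y)=\min\Bigl\{1,\frac{1-|y|}{1-c}\Bigr\},\qquad
 m(y)=\begin{cases}
   y,&|y|\leq c,\\
   c\,\sgn(y)\,\ell(y),&c\leq|y|\leq1 .
 \end{cases}
\]
With these functions, $H$ is given by the formula in
\eqref{eq:movement}. The slope of its upper boundary $\ell+tm$ drops by
$(1-t)/(1-c)$ at $y=-c$ and by $(1+t)/(1-c)$ at $y=c$. Both drops are
positive, so $|t|<1$.

When $t$ is replaced by $1$, the first drop vanishes. The upper boundary
then has a single corner, and by symmetry so does the lower one. Hence
$R_1$ is a parallelogram, and Lemma~\ref{lem:chords} gives
$\Q(K,H)\geq\Q(K,R_1)=1$.
\end{proof}

\subsection{Proof of the inequalities}

\begin{proof}[Proof of \eqref{eq:planes} and \eqref{eq:main}]
For linearly independent $x$ and $y$, the map
$(\alpha,\beta)\mapsto\alpha x+\beta y$ multiplies areas by
$|x\wedge y|$. Therefore
\[
 \frac{|K\cap\Span(x,y)|_2}{|x\wedge y|}
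 =\int_{\R^2}\mathbf 1_K(\alpha x+\beta y)\dd\alpha\dd\beta .
\]
Consider the planar bodies
\[
 H_{\alpha,\beta}=\{s\in[-1,1]^2:|\alpha s_1+\beta s_2|\leq1\},
 \qquad p(\alpha,\beta)=\frac{|H_{\alpha,\beta}|}4 .
\]
The polar of $H_{\alpha,\beta}$ is the convex hull of $\pm(1,0)$,
$\pm(0,1)$, and $\pm(\alpha,\beta)$. By the first description in
\eqref{eq:two},
\[
 K\otimes H_{\alpha,\beta}
 =\{(x,y):x\in K,\ y\in K,\ \alpha x+\beta y\in K\}.
\]
Fubini's theorem now yields
\begin{equation}\label{eq:average}
 \B(K)=\int_{\R^2}\frac{|K\otimes H_{\alpha,\beta}|}{|K|^2}
                 \dd\alpha\dd\beta
      =\int_{\R^2}\Q(K,H_{\alpha,\beta})\,p(\alpha,\beta)^n
                 \dd\alpha\dd\beta .
\end{equation}
The integrand is at most $\max\{1,|\alpha|,|\beta|\}^{-n}$, as one sees
by integrating first in $x$ or first in $y$. Since $n\geq3$, the
integral is finite.

Each $H_{\alpha,\beta}$ is a hexagon or a parallelogram, so
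$\Q(K,H_{\alpha,\beta})\geq1$ by Lemma~\ref{lem:hexagon}. For
$K=[-1,1]^n$ this factor is identically one. Thus
\[
 \B(K)\geq\int_{\R^2}p^n\dd\alpha\dd\beta=\B([-1,1]^n).
\]

Now let $n=3$. The linear Blaschke--Petkantschin formula
\cite[Theorem 7.2.1]{SW} states that, for measurable $G\geq0$,
\[
 \int_{\R^3}\int_{\R^3}G(x,y)\dd x\dd y
 =\frac12\int_{\mathbb S^2}\int_{u^\perp}\int_{u^\perp}
        G(x,y)\,|x\wedge y|\dd x\dd y\dd u .
\]
Applied to the integral defining $\B(K)$, it gives
\[
 |K|^2\,\B(K)=\frac12\int_{\mathbb S^2}|K\cap u^\perp|_2^3\dd u
             =\frac32\,|IK| .
\]
Proposition~\ref{prop:constant} below shows that
$\B([-1,1]^3)=9+3\pi^2/16$. Hence \eqref{eq:planes} and \eqref{eq:main}
are equivalent.
\end{proof}

\begin{proof}[Proof of \eqref{eq:operators}]
Let $R\subset\R^d$ be a symmetric body. There is a sequence of bodies,
each obtained from $R$ by finitely many Steiner symmetrizations in
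hyperplanes through the origin, which converges to a centered ball
\cite[Section 10.3]{S}. Lemma~\ref{lem:chords} and the continuity of
$\Q$ imply
\begin{equation}\label{eq:ball}
 \Q(K,B_2^d)\geq\Q(K,R).
\end{equation}
Taking $R=[-1,1]^d$ gives $\Q(K,B_2^d)\geq1$, which is
\eqref{eq:operators}.
\end{proof}

\subsection{Equality and the sharp constant}

Parallelotopes give equality in both theorems, since $\Q(K,\cdot)=1$
for them. Conversely, suppose that equality holds in
\eqref{eq:planes}. By \eqref{eq:average} and continuity,
$\Q(K,H_{\alpha,\beta})=1$ for all $\alpha,\beta$. Every symmetric
hexagon $H$ is a linear image of some $H_{\alpha,\beta}$, so
$\Q(K,H)=1$. Equality in \eqref{eq:operators} has the same consequence:
apply \eqref{eq:ball} to $R=H\times[-1,1]^{d-2}$, and use
\eqref{eq:product} and Lemma~\ref{lem:hexagon}. The following
proposition therefore settles both equality statements.

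\begin{proposition}[Equality]\label{prop:equality}
If $\Q(K,H)=1$ for every symmetric hexagon $H$, then $K$ is a
parallelotope.
\end{proposition}

\begin{proof}
We may assume $n\geq2$. For $\lambda>1$, take the parallelogram
\[
 R=\{(y,s):|s|\leq1,\ |s-y|\leq\lambda\}.
\]
Its chords have half-length $\min\{1,(\lambda+1-|y|)/2\}$, so $R_0$ is
a hexagon. Thus $\Q(K,R_0)=1=\Q(K,R)$. In this case $Y$ is a single
vector $z\in(\lambda+1)K$, and $F_1(z)=K\cap(z+\lambda K)$. By
Lemma~\ref{lem:chords}, for almost every $z\in\R^n$ this intersection
has volume zero or has a center of symmetry.

Let $x_0\in\partial K$ have a unique outer unit normal $u$, and let
$|\tau|<h_K(u)$. For each integer $j\geq2$, choose a point $z_j$ within
distance $1/j$ of $\tau u-jx_0$ at which the preceding conclusion holds
with $\lambda=j$. The sets $j(K-x_0)$ increase with $j$, and the closure
of their union is the half-space $\{\langle x,u\rangle\leq0\}$. It
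follows that $K\cap(z_j+jK)$ converges in the Hausdorff metric to the cap
\[
 C_\tau=\{x\in K:\langle x,u\rangle\leq\tau\},
\]
which has nonempty interior. The intersections therefore have a center
of symmetry for large $j$, and so does their limit $C_\tau$.

The two faces of $C_\tau$ with outer normals $u$ and $-u$ thus have the
same $(n-1)$-dimensional volume. The first is the section
$K\cap\{\langle x,u\rangle=\tau\}$. The second is $-F$, where $F$ is the
face of $K$ with outer normal $u$. Integration in $\tau$ gives
\[
 |K|=2h_K(u)\,|F|_{n-1}.
\]
So $F$ is a facet, and the cone over $F$ with apex at the origin has
volume $|K|/(2n)$.

Cones over distinct facets have disjoint interiors. Hence at most $2n$
vectors occur as normals at boundary points with a unique normal. Such
points are dense in $\partial K$, and $K$ is the intersection of the
supporting half-spaces at them. Thus $K$ is a bounded intersection of at
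most $n$ symmetric slabs, that is, a parallelotope.
\end{proof}

It remains to evaluate the functional on the three-dimensional cube.

\begin{proposition}[The constant]\label{prop:constant}
One has
\[
 \int_{\R^2}p(\alpha,\beta)^3\dd\alpha\dd\beta=9+\frac{3\pi^2}{16}.
\]
\end{proposition}

\begin{proof}
The function $p$ is even in each variable, so consider
$\alpha,\beta\geq0$. It equals $1$ for $\alpha+\beta\leq1$, equals
$1/\alpha$ for $\alpha\geq1+\beta$, and equals $1/\beta$ for
$\beta\geq1+\alpha$. The integral of $p^3$ over each of these three
regions is $1/2$. Let $J$ be the integral over the rest of the quadrant.
The required quantity is $6+4J$.

Parametrize the remaining region by
\[
 \alpha=1-a+c,\qquad\beta=a+c,\qquad 0<a<1,\quad c>0 .
\]
The Jacobian has absolute value $2$. Put $q=a(1-a)$, so that
$\alpha\beta=q+c+c^2$. Here $H_{\alpha,\beta}$ is the square with two
corners of area $2c^2/(\alpha\beta)$ removed, and
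$p=1-c^2/(\alpha\beta)$. With $c=rq$ and $\kappa=r^2/(1+r)$, this
becomes $p=(1+\kappa q)^{-1}$. Consequently,
\[
 J=2\int_0^\infty\!\!\int_0^1\frac{q\dd a\dd r}{(1+\kappa q)^3}
  =-\int_0^\infty\frac{\dd g}{\dd\kappa}\dd r,
 \qquad
 g=\int_0^1\frac{\dd a}{(1+\kappa q)^2}.
\]

Introduce $x=r/(r+2)\in(0,1)$. Then
\[
 \kappa=\frac{4x^2}{1-x^2},\qquad
 \frac{\dd r}{\dd\kappa}=\frac12+\frac{1+x^2}{4x},\qquad
 1+\kappa q=\frac{1-x^2(1-2a)^2}{1-x^2}.
\]
As a function of $x$, the quantity $g$ decreases from $1$ to $0$, and
\[
 g=(1-x^2)^2\sum_{k\geq0}\frac{k+1}{2k+1}\,x^{2k}
  =1+\sum_{k\geq1}\frac{4x^{2k}}{(2k+1)(2k-1)(2k-3)} .
\]
The coefficients with $k\geq2$ are positive, so we may integrate term by
term:
\[
 J=\frac12-\int_0^1\frac{1+x^2}{4x}\,\frac{\dd g}{\dd x}\dd x
  =\frac12-\sum_{k\geq1}\frac{8k^2}{(2k+1)^2(2k-1)^2(2k-3)} .
\]
The general term of the last series is
\[
 \frac9{32}\Bigl(\frac1{2k-3}-\frac1{2k-1}\Bigr)
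 -\frac3{32}\Bigl(\frac1{2k-1}-\frac1{2k+1}\Bigr)
 -\frac1{4(2k-1)^2}-\frac1{8(2k+1)^2}.
\]
Its sum is therefore
\[
 -\frac9{32}-\frac3{32}-\frac{\pi^2}{32}
 -\frac18\Bigl(\frac{\pi^2}8-1\Bigr)
 =-\frac14-\frac{3\pi^2}{64}.
\]
Hence $J=3/4+3\pi^2/64$, and $6+4J=9+3\pi^2/16$.
\end{proof}

This completes the proofs of Theorems~\ref{thm:main}
and~\ref{thm:operators}.

\section{Additional remarks}
\label{sec:remarks}

\subsection{The volume ratio theorem as a limit}

Suppose that $B_2^n$ is the ellipsoid of maximal volume in $K$. John's
theorem provides unit vectors $a_i\in K^\circ$ and weights $c_i>0$ with
$\sum_ic_ia_ia_i^{T}=\mathrm{Id}$ and $\sum_ic_i=n$. If
$XB_2^d\subset K$, then
\[
 \|X\|_{\mathrm{HS}}^2=\sum_ic_i|X^{T}a_i|^2\leq n .
\]
The set in \eqref{eq:operators} thus lies in a Euclidean ball of radius
$\sqrt n$ in $\R^{nd}$, and
\[
 \frac{|K|}{2^n}\leq
 \Bigl(\frac{\omega_{nd}\,n^{nd/2}}{\omega_d^{\,n}}\Bigr)^{1/d}.
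\]
By Stirling's formula the right-hand side tends to $1$ as $d\to\infty$.
This recovers Ball's bound $|K|\leq2^n$ \cite{B89}.

\subsection{Higher dimensions}

Our results suggest the question whether
\begin{equation}\label{eq:question}
 \Q(K,R)\geq1
\end{equation}
for all pairs of symmetric bodies. We do not know the answer.

The bodies $R=\{s\in[-1,1]^d:|\langle\alpha,s\rangle|\leq1\}$, with
$\alpha\in\R^d$, are already of interest. For $d=n-1$, the
Blaschke--Petkantschin formula shows as above that $|IK|$ is a constant
multiple of the integral of $|K\otimes R|$ over $\alpha$. So
\eqref{eq:question} for these bodies would give the reverse intersection
inequality in $\R^n$.

For $\alpha=(1,\dots,1)$, the number $|K\otimes R|/|K|^{d+1}$ is the
density at the origin of a sum of $d+1$ independent uniform points of
$K$. Let $\Sigma$ be the covariance matrix of one such point. The local
central limit theorem gives
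\[
 \lim_{d\to\infty}\Q(K,R)=\frac{|K|}{\sqrt{\det(12\Sigma)}} .
\]
Thus \eqref{eq:question} would also imply that the cube has the largest
isotropic constant among symmetric bodies.

\subsection{A limitation of the symmetrization argument}

Suppose that a polygon has the form $R_t$ with $|t|<1$. The functions
$\ell+tm$ and $\ell-tm$ are both combinations of the concave functions
$\ell\pm m$ with positive weights, so they have the same corners. Every
vertex lying over the interior of $P$ must then be joined to another
vertex by a chord in the direction of the movement.

For a symmetric hexagon, the direction of a short diagonal has this
property. For a symmetric octagon, it requires a diagonal parallel to a
side, or a short diagonal parallel to one through the center. A generic
octagon has neither. Lemma~\ref{lem:hexagon} therefore has no direct
analogue for octagons, and this argument does not give
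\eqref{eq:question} for all planar $R$.

\end{document}
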